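\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\En}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\oo}{\bar o(1)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\KL}{KL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{\textbf{On the density of thinnest coverings by Euclidean balls}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
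Let $\theta_n$ be the least density of a covering of $\R^n$ by congruent Euclidean balls. We prove that
$$
\liminf_{n\to\infty}\frac{\theta_n}{n}\geq 1 .
$$
This improves the 1959 simplex bound $(e^{-3/2}+o(1))n$ of Coxeter, Few and Rogers by the factor $e^{3/2}\approx4.48$. No assumption is made on the structure or the multiplicity of the covering. We treat the balls containing a random point as violated constraints and repair them by a short perturbation, as in the study of random linear programs. The main step shows that an arbitrary set of centers of linear density offers no more resistance to this repair than independent random constraints.
\end{abstract}

\section{Introduction}

\subsection{Problem setup and motivation}

Let $X\subset\R^n$ be a locally finite set such that the closed unit balls centered at its points cover $\R^n$. The (lower) \emph{density} of the covering is
$$
\liminf_{R\to\infty}\frac{\#(X\cap[-R,R]^n)\,{\rm vol}(B_2^n)}{(2R)^n},
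$$
and $\theta_n$ is the infimum of the densities of such coverings. The best bounds in the literature are
\begin{equation}\label{known}
(e^{-3/2}+o(1))\,n\leq\theta_n\leq(1/2+o(1))\,n\log n ,
\end{equation}
due to Coxeter, Few and Rogers \cite{CFR} and to Dumer \cite{Dumer}. The lower bound has stood since 1959; see \cite{BGLPS} for its recent status. We answer the following question in the affirmative: {\it can the leading term of the Coxeter--Few--Rogers bound be improved?}

\medskip

There are two ways to look at this question.
\begin{itemize}
\item[(i)] The bound of \cite{CFR} is proved for each Delaunay simplex separately, and it is an equality for the regular simplex. An improvement must therefore use the way in which different simplices fit together.
\item[(ii)] An uncovered point is a solution of the system $|x-v|>1$, $v\in X$. The density is the mean number of constraints violated by a random point. Thus we are asking how many violated constraints can always be repaired in $n$ dimensions.
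\end{itemize}

We take the second point of view. The guiding idea is that of Bakhshi, Ostrowski and Tikhomirov \cite{BOT}: start from a point violating few constraints, correct it by a short combination of constraint normals, and use that every other constraint sees the correction as a subgaussian perturbation. In \cite{BOT} the last property comes from the independence of the rows of a random matrix. Here the constraints are deterministic and arbitrary, and most of the work goes into finding a substitute for independence.

\subsection{Notation}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the Hilbert--Schmidt norm of a matrix or a tensor, and $\KL$ for relative entropy. The letters $C,c$ denote positive constants which may depend on the parameters $K,\sigma,\kappa,t$ fixed in Subsection~\ref{norm}. Further dependence is shown by subscripts.

The symbol $o(1)$ refers to $n\to\infty$ with all other parameters bounded. For random variables it means convergence in probability, unless stated otherwise. An event is \emph{negligible} if it has probability $n^{-\omega(1)}$. We drop negligible events from expectations of variables with polynomially bounded second moments without comment.

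\subsection{Theoretical guarantees}

\begin{theorem}[Main result: a lower bound on the covering density]\label{main}
For every $\varepsilon>0$ and all sufficiently large $n$, every covering of $\R^n$ by congruent balls has density at least $(1-\varepsilon)n$.
\end{theorem}

Equivalently, every set with one point per unit volume misses some ball of volume $(1-o(1))n$. The theorem applies in particular to lattice coverings, for which the lower bound in \eqref{known} was also the best available \cite{LL}.

\begin{remark}
The theorem does not determine the order of $\theta_n$: the logarithmic gap in \eqref{known} remains. The proof uses compactness and gives no explicit rate for the error term.
\end{remark}

\subsection{Review of related literature}

\subsubsection{Coverings}

Rogers \cite{Rogers} showed that translates of any convex body cover $\R^n$ with density $(1+o(1))n\log n$, and Dumer \cite{Dumer} halved this for balls. Bukh, Gao, Liu, Pikhurko and Sun \cite{BGLPS} showed that random periodic sets of centers cannot beat Dumer's bound. A recent preprint \cite{OAI} constructs convex bodies whose covering density has order $n\log n$. These are specially built bodies, and the result gives no bound for balls.

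\subsubsection{Repairing violated constraints}

In \cite{BOT}, iterated block projections give the sharp lower bound on the value of a linear program with independent subgaussian coefficients. Abdalla, Vershynin and Zou \cite{AVZ} found a deterministic version under a restricted isometry assumption. Montanari, Zhong and Zhou \cite{MZZ} analyzed a linear programming method for the negative perceptron with Gaussian constraints. Jones and McPartlon \cite{JM} used a discrepancy algorithm to obtain lower bounds for coverings of the sphere. In our setting the normals are neither independent nor known to satisfy a restricted isometry property, and we cannot afford to lose constant factors.

\subsubsection{The mixed complex}

We perform the repair in one step, by solving a convex program. The regions on which its solution is affine form the mixed complex of Edelsbrunner \cite{Ed}. The binomial law in Lemma~\ref{structure} is a weighted form of the mixed volume identity of Edelsbrunner and Nikitenko \cite[Corollary~5.1]{EN}.

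\subsection{Organization of the paper}

Section~\ref{prelim} collects standard tools. Section~\ref{program} introduces the correction and proves a priori bounds. In Section~\ref{smoothing} we select an active constraint and let the starting point diffuse away from it. Section~\ref{response} shows that the component of the correction along the normal of this constraint can only increase as the starting point approaches its center. In Section~\ref{final} we show that, far from the center, this component satisfies the Gaussian bound on its exponential moment, and we deduce the theorem. The structure of the proof is as follows.
$$
\begin{array}{c}\text{A priori bounds}\\ \text{Proposition~\ref{apriori}}\end{array}
\to
\begin{array}{c}\text{Decorrelation}\\ \text{Propositions~\ref{pairs}, \ref{sparse}}\end{array}
\to
\begin{array}{c}\text{Rigidity}\\ \text{Theorem~\ref{rigid}}\end{array}
\to
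\begin{array}{c}\text{Gaussian bound}\\ \text{Lemmas~\ref{expo}, \ref{mean}}\end{array}
\to\ \text{Theorem~\ref{main}}
$$

\section{Preliminaries}\label{prelim}

\subsection{Standard Gaussian and entropy inequalities}

Let $\gamma=N(z,sI)$, and let $\mu,\mu'$ be probability measures. We use the following facts; see \cite{BGL} for general background.
\begin{itemize}
\item[(G1)] (Talagrand \cite{Tal}.) There is a coupling of $\mu$ and $\gamma$ with mean squared distance at most $2s\KL(\mu\,\|\,\gamma)$.
\item[(G2)] A $1$-Lipschitz function $f$ has $\Var_\gamma f\leq s$. With (G1), this gives $\E_\mu(f-\E_\gamma f)^2\leq 4s(1+\KL(\mu\,\|\,\gamma))$.
\item[(G3)] (Borell \cite{Bor}.) If a set of paths on $[0,T]$ has Wiener measure at least $1/4$, then with probability at least $1-\delta$ a Brownian path lies within uniform distance $C_\delta\sqrt T$ of it. The constant does not depend on the dimension.
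\item[(G4)] For every event $E$ we have $\mu(E)\log(1/\mu'(E))\leq\KL(\mu\,\|\,\mu')+1$.
\end{itemize}
Let $B_s$ be standard Brownian motion in $\R^n$ and $P_sf(x)=\E f(x+B_s)$.
\begin{itemize}
\item[(G5)] For tensor-valued $f$ we have $\nabla P_sf(x)=s^{-1}\E[B_s\otimes f(x+B_s)]$. By Bessel's inequality, $\|\nabla P_sf\|^2\leq s^{-1}P_s\|f\|^2$. If $f$ is periodic and $x$ is uniform, then $\frac{d}{ds}\E\|P_sf(x)\|^2=-\E\|\nabla P_sf(x)\|^2$.
\item[(G6)] (De Bruijn's identity.) For $f,h\geq0$ with Gaussian decay,
$\frac{d}{ds}\int P_sf\log\frac{P_sf}{P_sh}=-\frac12\int P_sf\,\big|\nabla\log\frac{P_sf}{P_sh}\big|^2$.
\item[(G7)] (Time reversal \cite{HP}.) Brownian motion with initial density proportional to $f$, run backwards in time, is a diffusion with identity covariance and with drift $\nabla\log P_sf$ at time $s>0$.
\end{itemize}

\subsection{Normalization}\label{norm}

Suppose that Theorem~\ref{main} fails. Then there is $K<1$ such that, for infinitely many $n$, some covering has density less than $Kn$. We work along these $n$ and pass to subsequences when needed. By repeating periodically the balls that meet a large cube, we may assume that $X$ is periodic. We rescale so that \emph{the balls have radius $n$}, and take a lattice of periods whose non-zero vectors are longer than $100n$. Configurations are considered modulo this lattice, and a \emph{uniform point} is uniform on the corresponding torus.

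Fix $\sigma\in(0,1/10)$ and $\kappa,t$ with
$$
\max\{1/2,\ K/(1-\sigma)\}<\kappa<t<1 .
$$
We enlarge the balls slightly at random. Let $\nu=(\nu_v)_{v\in X}$ be periodic weights, independent for different classes, with density proportional to $e^{z/\sigma}$ on $[-n,0]$. Put
$$
u_v(x)=\frac{|x-v|^2-n^2}{2n},\qquad U_v(x)=u_v(x)+\nu_v,\qquad a_v(x)=\nabla u_v(x)=\frac{x-v}{n}.
$$
Then $U_v(x+z)=U_v(x)+\ip{a_v(x)}z+|z|^2/(2n)$, and the covering property gives $\min_vU_v\leq0$ everywhere.

Let $x$ be uniform and independent of $\nu$. Polar coordinates and the bound $(1+2z/n)_+^{n/2-1}\leq e^{z+2/n}$ give, for $g\geq0$,
\begin{equation}\label{count}
\E\sum_vg(u_v(x),\nu_v)\leq e^{2/n}Kn\int_\R\E\, g(z,\nu_v)\,e^z\,dz .
\end{equation}
Since $\E e^{-\nu_v}\leq1/(1-\sigma)$, for large $n$ we obtain
\begin{equation}\label{count2}
\E\sum_vg(U_v(x))\leq\kappa n\int_\R g(z)e^z\,dz .
\end{equation}
We also note that the mean number of centers within distance $4n$ of $x$ is at most $n4^n$.

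\section{The correction program}\label{program}

For $x\in\R^n$ let $q=q(x)$ solve
\begin{equation}\label{prog}
\text{maximize}\quad tn\,\min_vU_v(q)-\tfrac12|q-x|^2,\qquad q\in\R^n .
\end{equation}
The objective is strongly concave, because $\min_vU_v(q)-|q|^2/(2n)$ is concave and $t<1$. We call $y=q-x$ the \emph{correction}, $\ell=\min_vU_v(q)\leq0$ the \emph{level}, and $d_v(x)=U_v(q)-\ell\geq0$ the \emph{slack} of $v$. The optimality conditions provide multipliers $\lambda_v=\lambda_v(x)\geq0$ with $\lambda_vd_v=0$ and
\begin{equation}\label{kkt}
\sum_v\lambda_v=tn,\qquad \sum_v\lambda_va_v(q)=y,\qquad\text{so that}\qquad\sum_v\lambda_va_v(x)=(1-t)y .
\end{equation}
Let $S=S(x)=\{v:\lambda_v>0\}$, $k=\#S-1$ and $\zeta_v=-\nabla\lambda_v$. Lemma~\ref{structure} shows that these are well defined. All these objects depend on $\nu$ as well as on $x$.

Comparing $q$ with $x$ in \eqref{prog} gives
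\begin{equation}\label{crude}
|y|^2\leq2n\max_v\,(U_v(x))_-\leq3n^2 .
\end{equation}
If $d_v=0$, then $u_v(q)\leq n$. Hence $|a_v(q)|\leq\sqrt3$ and $|a_v(x)|\leq2\sqrt3<4$. For large $n$, the bound $|a_v(x)|<4$ also holds whenever $d_v$ is at most a fixed constant.

This section is devoted to the following estimates.

\begin{prop}[A priori bounds]\label{apriori}
Let $x$ be uniform and independent of $\nu$.
\begin{itemize}
\item[(a)] Outside a negligible event, $k\geq n/4$, $|y|\leq\sqrt n\log n$, and $|a_v(x)|=1+O(n^{-1/3})$ for all $v\in S$.
\item[(b)] Each of the following has expectation at most $Cn$:
$$
|y|^2,\qquad\sum_v\lambda_v^2,\qquad\sum_v\lambda_v\big(|u_v(x)|+|U_v(x)|+(U_v(x))_-^2\big),\qquad\sum_v|\zeta_v|^2 .
$$
\item[(c)] For every fixed $L\geq0$,
$$
\E\Big\|\sum_{v\in S}a_v(x)a_v(x)^\top\Big\|^2\leq Cn,\qquad
\E\Big\|\sum_{v:\,\lambda_v>L}\lambda_va_v(x)a_v(x)^\top\Big\|^2\leq\frac{Cn}{1+L}+o(n).
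$$
Replacing $a_v(x)$ by $a_v(x+B_s)$, with $s$ bounded, changes these matrices by $o(\sqrt n)$ in $L^2$.
\end{itemize}
\end{prop}

\subsection{Auxiliary results}

\begin{lemma}\label{structure}
For almost every $\nu$, the maps $q$ and $\lambda_v$ are unique, continuous and piecewise affine, and the following hold.
\begin{itemize}
\item[(a)] For uniform $x$, the variable $k$ is binomial with parameters $n,t$. Given $(\nu,S,q)$, the vector $\lambda/(tn)$ is uniform on the probability simplex indexed by $S$.
\item[(b)] Let $\Pi=\Pi(x)$ be the orthogonal projection onto ${\rm span}(S-S)$. For almost every $x$ and every $z\in\R^n$,
$$
Dy=\frac{tI-\Pi}{1-t},\qquad\sum_v\zeta_v=0,\qquad\sum_v\zeta_v\,a_v(z)^\top=\Pi .
$$
\item[(c)] For any $x,x'$, the increment $\Delta=q(x')-q(x)$ satisfies
\begin{equation}\label{twopoint}
(1-t)|\Delta|^2+\sum_v\lambda_v(x)d_v(x')+\sum_v\lambda_v(x')d_v(x)=\ip{x'-x}\Delta .
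\end{equation}
In particular, $q$ is $C$-Lipschitz and $\sum_v\lambda_v(x)d_v(x')\leq C|x-x'|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
An affine dependence among the minimizers of $v\mapsto U_v(q)$ forces a linear relation among their weights. So almost surely the minimizers are affinely independent for every $q$. The sets of points with given minimizers are the relatively open faces $F^*$ of the power diagram. The convex hull of the minimizers is a simplex $F$, orthogonal to $F^*$ and of complementary dimension.

Condition \eqref{kkt} says that $x=(1-t)q+tp$, where $q\in F^*$ and $p=(tn)^{-1}\sum\lambda_vv\in F$. Thus the sets $(1-t)F^*+tF$ partition $\R^n$. Inside each of them $Dq=(I-\Pi)/(1-t)$ and $Dp=\Pi/t$. This proves (b) and the second claim of (a). It also shows that $\Prob\{k=i\mid\nu\}=b_it^i(1-t)^{n-i}$ with $b_i$ independent of $t$. These probabilities add up to one for every $t\in(0,1)$, so $b_i=\binom ni$.

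For (c), note that
\begin{equation}\label{slack}
d_v(x')-d_v(x)=\ip{a_v(q(x))}\Delta+b,
\end{equation}
where $b$ does not depend on $v$. Multiply by $\lambda_v(x')-\lambda_v(x)$ and sum. These coefficients add up to zero, and their combination of the vectors $a_v(q(x))$ equals $(1-t)\Delta-(x'-x)$.
\end{proof}

The next lemma is the reason for introducing the weights.

\begin{lemma}\label{noise}
Fix $L>0$ and let $n$ be large. For almost every $x$ and every $w\in X$ with $|x-w|\leq4n$,
$$
\Prob_\nu\{d_w(x)\leq L,\ \nu_w\geq-n/2\}\leq2e^{L/\sigma}\,\Prob_\nu\{w\in S(x)\},
\qquad
\E_\nu|\zeta_w|^2\leq C\,\E_\nu\lambda_w+Cne^{-n/\sigma}.
$$
\end{lemma}

\begin{proof}
The translates of $w$ are too far from $x$ to be active, so we may delete them. Fix the remaining weights other than $\nu_w$. Let $q',\ell'$ be the solution and the level of the program without $w$, and put $\tau=\ell'-u_w(q')$. If $\nu_w\geq\tau$, then $q=q'$ and $d_w=\nu_w-\tau$. If $\nu_w<\tau$, then $\lambda_w>0$. The first claim follows from the form of the distribution function of $\nu_w$.

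By duality, the value of \eqref{prog} is concave in $\nu_w$ with derivative $\lambda_w$. Hence $\lambda_w$ is non-increasing in $\nu_w$. On an interval where $S\ni w$ is constant, derivatives in $\nu_w$ satisfy
$$
(1-t)\dot q=\sum_v\dot\lambda_va_v(q),\qquad\sum_v\dot\lambda_v=0,\qquad\ip{a_v(q)}{\dot q}+\one_{\{v=w\}}=\dot\ell\quad(v\in S).
$$
By Lemma~\ref{structure}(b) and affine independence, $\dot q=-\zeta_w$ and $\dot\lambda_w=-(1-t)|\zeta_w|^2$. Integrating by parts against the density of $\nu_w$ gives the second claim; the last term there is the boundary term at $-n$.
\end{proof}

\begin{lemma}\label{bundle}
For uniform $x$ we have $\E\sum_ve^{-U_v(x)}\one_{\{0<\lambda_v\leq1\}}\leq Cn$.
\end{lemma}

\begin{proof}
Fix $\nu$ and $v$, and place $v$ at the origin. Let $F$ be a simplex of dimension $k\geq1$ with vertex $v$. The points of $(1-t)F^*+tF$ have the form $x=(1-t)q+t\rho p'$. Here $q\in F^*$, the point $p'$ lies in the facet of $F$ opposite to $v$, and $\rho=1-\lambda_v/(tn)$. The volume element is $\rho^{k-1}d\rho$ times a measure in $(q,p')$.

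Now let $\rho$ range over $(0,\infty)$. The resulting sets are disjoint for different $F$, since $q$ is the point of the power cell of $v$ nearest to $x/(1-t)$. For fixed $q,p'$, the function $f(\rho)=\rho^{k-1}e^{-u_v(x)}$ satisfies $(\log f)''\geq-Cn$ on $[1/2,2]$, because $|p'|\leq4n$. Integrating over an interval of length $n^{-1/2}$ on the side of $\rho_0$ towards which $f$ increases, we get
$$
\int_0^\infty f\geq cn^{-1/2}f(\rho_0),\qquad\rho_0\in[3/4,1].
$$
The condition $0<\lambda_v\leq1$ confines $\rho$ to an interval of length $1/(tn)$. Therefore
$$
\int_{\{0<\lambda_v\leq1\}}e^{-u_v(x)}dx\leq\frac C{\sqrt n}\int_{\R^n}e^{-u_v(x)}dx=\frac{C(2\pi en)^{n/2}}{\sqrt n}\leq C\,{\rm vol}(nB_2^n).
$$
Multiply by $e^{-\nu_v}$, take the expectation, sum over one period and divide by its volume.
\end{proof}

\subsection{Proof of Proposition~\ref{apriori}}

\emph{Part (a).} The bound on $k$ follows from Lemma~\ref{structure}(a). By \eqref{count2}, outside a negligible event $\min_vU_v(x)\geq-\frac12\log^2n$, and \eqref{crude} then bounds $|y|$. It follows that $U_v(x)\leq4\sqrt n\log n$ for $v\in S$. By \eqref{count}, the event that some center with this property has $\nu_v<-n^{2/3}$ is negligible. So $|u_v(x)|\leq2n^{2/3}$ on $S$, and $|a_v(x)|^2=1+2u_v(x)/n$.

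\medskip

\emph{Part (b).} Lemma~\ref{structure}(a) gives $\E\sum\lambda_v^2=2(tn)^2\,\E(k+2)^{-1}\leq Cn$. By Cauchy--Schwarz and \eqref{count2}, $\E\sum\lambda_v(U_v(x))_-^i\leq Cn$ for $i=1,2$. From \eqref{kkt},
$$
\sum_v\lambda_vU_v(x)+(1-t/2)|y|^2=tn\,\ell\leq0 .
$$
This bounds $\E|y|^2$ and $\E\sum\lambda_v|U_v(x)|$. For any $h_v\geq0$, Jensen's inequality gives
\begin{equation}\label{jensen}
\E\sum_v\frac{\lambda_v}{tn}\log\frac{h_v}{\lambda_v}\leq\log\E\sum_v\frac{h_v}{tn}.
\end{equation}
Take $h_v=\exp(|\nu_v|-U_v(x)-|U_v(x)|)$. By \eqref{count} the right side is at most $C$, so $\E\sum\lambda_v|\nu_v|\leq Cn$. This bounds $\E\sum\lambda_v|u_v(x)|$. The bound on $\sum|\zeta_v|^2$ follows by summing Lemma~\ref{noise} over $w$.

\medskip

\emph{Part (c).} Put $g_v=a_v(q)$. We first show that
\begin{equation}\label{gram}
\E\sum_{v,w\in S}\ip{g_v}{g_w}^2\leq Cn .
\end{equation}
The reason is that large inner products would make $U_v(x)$ fluctuate more than Lemma~\ref{bundle} allows.

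Let $\E'$ refer to the law of $(\nu,x,v)$ with density proportional to $\one_{\{1/2\leq\lambda_v\leq1,\ k\geq n/4\}}$. Given $(\nu,S,q)$ with $k\geq n/4$, each $v\in S$ satisfies this condition with probability at least $c$. So the normalizing constant has order $n$. Lemma~\ref{bundle} and part (b) give
$$
\E'e^{-U_v(x)}\leq C,\qquad\E'|U_v(x)|\leq C,\qquad\E'|y|^2\leq Cn .
$$
Choose $\lfloor k/2\rfloor$ disjoint pairs $\{w_i,w_i'\}$ in $S\setminus\{v\}$ uniformly at random. Exchanging the multipliers within a pair preserves the law. Conditionally on everything except these exchanges,
$$
x=x^*+\sum_i\epsilon_ih_i,\qquad h_i=\delta_i(g_{w_i}-g_{w_i'}),\qquad\delta_i=\tfrac12|\lambda_{w_i}-\lambda_{w_i'}|,
$$
with independent uniform signs $\epsilon_i$. With $b_i=\ip{a_v(x^*)}{h_i}$ we have
$$
U_v(x)=U_v(x^*)+\sum_i\epsilon_ib_i+\frac1{2n}\Big|\sum_i\epsilon_ih_i\Big|^2 .
$$
Let $J=\{i:\delta_i\leq1\}$. For $i\in J$ we have $|h_i|\leq4$ and $|b_i|\leq16$. Change the law of these signs so that $\epsilon_i$ has mean $m_i=-b_i/20$. The relative entropy of the change is at most $\sum_Jm_i^2$. The mean of $U_v(x)$ increases by at most $\sum_Jm_ib_i+4\sum_Jm_i^2$. By the Gibbs variational principle,
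$$
\log\E_\epsilon e^{-U_v(x)}\geq-\E_\epsilon U_v(x)+c\sum_{i\in J}b_i^2 .
$$
Averaging and using Jensen's inequality, we get $\E'\sum_Jb_i^2\leq C$. Since $g_v-a_v(x^*)=\E_\epsilon y/n$, also $\E'\sum_J\ip{g_v}{h_i}^2\leq C$.

Given $(\nu,S,q,v)$ and the pairs, $\delta_i^2\one_{\{\delta_i\leq1\}}$ has mean at least $c$. Averaging over the pairs, we obtain
$$
\E\sum_{v\in S}\Big(\sum_{w\in S\setminus\{v\}}\ip{g_v}{g_w}^2-\frac1k\Big\langle g_v,\sum_{w\in S\setminus\{v\}}g_w\Big\rangle^2\Big)\one_{\{k\geq n/4\}}\leq Cn .
$$
Finally, $\sum_{w\in S}g_w=\frac{k+1}{tn}\E[y\mid\nu,S,q]$ has second moment at most $Cn$. This proves \eqref{gram}.

For $k\geq n/4$ we have $\E[\lambda_v^2\one_{\{\lambda_v>L\}}\mid\nu,S,q]\leq C/(1+L)$. So \eqref{gram} gives both bounds in (c) with $a_v(q)$ in place of $a_v(x)$. It remains to change the base point. Let $M(z)=\sum c_va_v(z)a_v(z)^\top$ with $c_v\geq0$ and $\sum c_v\leq2n$. Then $|\sum c_va_v(z)|^2\leq2n\|M(z)\|$. Hence, for $|z-z'|\leq\sqrt n\log n$,
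$$
\|M(z')-M(z)\|\leq C\|M(z)\|^{1/2}\log n+C\log^2n .
$$
Together with (a), this completes the proof. \qed

\section{Gaussian smoothing}\label{smoothing}

From now on we use the following probability space. Let $x_0$ be uniform and independent of $\nu$. Choose a center $v$ with probability $\lambda_v(x_0)/(tn)$. Let $x_s=x_0+B_s$ with an independent Brownian motion $B$, and put $a_s=a_v(x_s)$.

Each $x_s$ is uniform and independent of $\nu$. Given $(\nu,x_s)$, the center $v$ has law $p_v^s(x_s)/(tn)$, where $p_v^s=P_s\lambda_v$. On a bounded time interval and outside a negligible event, the vectors $a_s$ are uniformly within $o(1)$ of each other and have norm $1+o(1)$.

\begin{lemma}\label{entropy}
Let $T\geq1$ and $0\leq s<T$.
\begin{itemize}
\item[(a)] The relative entropy of the law of $x_s$ given $(\nu,v,x_T)$ with respect to $N(x_T,(T-s)I)$ has mean at most $CT$. The same holds given $(v,x_T)$.
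\item[(b)] The mutual information of $\nu$ and $(v,x_T)$ is at most $C$.
\end{itemize}
\end{lemma}

\begin{proof}
The first mean equals $\E\log p_v^s(x_s)-\E\log p_v^T(x_T)$. The first term is at most $C$, since $\E\sum_w p_w^s(x_s)^2\leq Cn$. Put $h_w=\exp(-u_w-|u_w|)$. As in \eqref{jensen}, $\E\log(h_v(x_T)/p_v^T(x_T))\leq C$. So the second term is at most $C+2\E|u_v(x_T)|\leq CT$. Convexity removes the conditioning on $\nu$.

By data processing, it suffices to prove (b) at time $0$. There the mutual information is $\E\log\lambda_v(x_0)-\E\log\bar\lambda_v(x_0)$, where $\bar\lambda_w=\E_\nu\lambda_w$. The same two estimates bound it by $C$.
\end{proof}

Split the logarithmic gradient into its radial and tangential parts:
$$
\varphi_s=\nabla\log p_v^s(x_s)=-\alpha_sa_s+\psi_s,\qquad\psi_s\perp a_s .
$$
With $H(x)=\sum_w\lambda_w(x)a_w(x)a_w(x)^\top$, define
$$
\En(s)=\E\big[|\psi_s|^2+|a_s|^2(\alpha_s-1)^4\big]+\frac1n\E\big[\|P_sDy(x_s)\|^2+\|\nabla P_sH(x_s)\|^2\big].
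$$

\begin{lemma}\label{energy}
For every fixed $T$ we have $\int_1^T\En(s)\,ds\leq C+o(1)$, with $C$ independent of $T$.
\end{lemma}

\begin{proof}
For the last two terms use (G5) and Proposition~\ref{apriori}. Next, $\varphi_s=-s^{-1}\E[B_s\mid\nu,v,x_s]$. So $\alpha_s$ is a conditional expectation of
$$
\frac{\ip{B_s}{a_s}}{s|a_s|^2}=\frac{\ip{B_s}{a_0}+|B_s|^2/n}{s|a_s|^2}.
$$
Since $B_s$ is independent of $a_0$, this gives $\E|a_s|^2(\alpha_s-1)^4\leq3s^{-2}+o(1)$.

Finally, let $h_w$ be as in the previous proof and put $f(s)=\E\log\big(p_v^s(x_s)/P_sh_v(x_s)\big)$. Then $f(1)\leq f(0)\leq C$ by data processing and Proposition~\ref{apriori}(b), while $f(s)\geq-C$ by Jensen's inequality. The function $P_sh_v$ is radial about $v$. Hence (G6) gives $f'(s)\leq-\frac12\E|\psi_s|^2$.
\end{proof}

\begin{lemma}[Approximate isotropy]\label{isotropy}
Let $M=M(\nu,x_s)$ be a symmetric matrix with $0\preceq M\preceq bI$, where $b$ is non-random. For every $\delta\in(0,1]$,
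$$
\E\ip{Ma_s}{a_s}\leq(1+\delta)\frac{\E\tr M}n+C_\delta\,b\,\En(s).
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{structure}(b), $\sum_w\nabla p_w^s\,a_w^\top=-P_s\Pi=-tI+(1-t)P_sDy$. Therefore
$$
\E\big[\alpha_s\ip{Ma_s}{a_s}-\ip{Ma_s}{\psi_s}\big]=\frac{\E\tr M}n-\frac{1-t}{tn}\E\tr(M\,P_sDy).
$$
For $\delta'>0$ we have $\alpha_s\geq1-\delta'-C_{\delta'}(\alpha_s-1)^4$. Since $M^2\preceq bM$, we also have
$$
|\ip{Ma_s}{\psi_s}|\leq\delta'\ip{Ma_s}{a_s}+\frac b{\delta'}|\psi_s|^2,\qquad|\tr(M\,P_sDy)|\leq\delta'\tr M+\frac b{\delta'}\|P_sDy\|^2 .
$$
Take $\delta'=\delta/10$.
\end{proof}

\paragraph{Choice of the time $T$.}
Pass to a subsequence along which $\int_{2^j}^{2^{j+1}}\En$ converges for every integer $j\geq0$. The limits are summable by Lemma~\ref{energy}. For each $j$ and $n$ choose $T=T(j,n)\in[2^j,2^{j+1}]$ at which $\En$ is at most its average over this interval.

We write $\oo$ for a quantity whose absolute value tends to zero under $\lim_{j\to\infty}\limsup_{n\to\infty}$; for random variables this is meant in probability. Thus
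\begin{equation}\label{choice}
T\,\En(T)=\oo,\qquad\lim_{T_0\to\infty}\ \sup_{j:\,2^j\geq T_0}\ \limsup_{n\to\infty}\int_{T_0}^T\En(s)\,ds=0 .
\end{equation}

\section{The response of the correction to a shift}\label{response}

Inside one cell, $q$ moves in a subspace of dimension about $(1-t)n$. A unit vector independent of this subspace would have a projection of length about $\sqrt{1-t}$ onto it. We show that the same upper bound holds for the normal of the selected constraint, even when the motion crosses many cells.

\begin{theorem}[Rigidity]\label{rigid}
Fix $M\geq1$ and $\delta>0$, and let $s=s(n)\geq0$ be bounded. With probability $1-o(1)$, for all points $z_1,\dots,z_4$ within distance $M$ of $x_s$, the vector $\Delta=q(z_1)-q(z_2)+q(z_3)-q(z_4)$ satisfies
$$
\ip{a_s}\Delta\leq\sqrt{1-t}\,|\Delta|+\delta .
$$
\end{theorem}

Since $|\Delta|\leq CM$, we may replace $a_s$ here by any vector within $o(1)$ of it.

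The proof has three stages. First, at the large time $T$, pairs of normals with a non-vanishing inner product carry little Hilbert--Schmidt mass. Second, this prevents $a_T$ from being correlated with any motion that releases only a few active constraints. Third, by \eqref{twopoint}, every bounded motion of $q$ is of this kind.

\subsection{Auxiliary results}

\begin{lemma}[No obtuse pairs]\label{obtuse}
Fix $\eta\in(0,1)$ and let $x$ be uniform. With probability $1-o(1)$, all centers $w,w'$ with $u_w(x),u_{w'}(x)\leq\log n$ satisfy $\ip{a_w(x)}{a_{w'}(x)}\geq-\eta$.
\end{lemma}

\begin{proof}
If the conclusion fails at $x$, select an offending pair. Put $\tau=\sqrt n$, $z=x+B_\tau$ and $h=a_w(z)+a_{w'}(z)$. For any fixed $\delta>0$, with conditional probability $1-o(1)$,
$$
u_w(z),u_{w'}(z)\leq(1/2+\delta)\tau,\qquad|h|^2\leq2-\eta,\qquad\ip{B_\tau}h\geq2(1-\delta)\tau .
$$
On the other hand, $z$ is uniform and independent of $B_\tau$. By \eqref{count}, with probability $1-o(1)$ at most $n^2e^{(1/2+\delta)\tau}$ centers satisfy the first inequality. Given such a $z$, the probability that some pair satisfies all the inequalities is at most
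$$
n^4\exp\Big((1+2\delta)\tau-\frac{2(1-\delta)^2}{2-\eta}\,\tau\Big).
$$
This is $o(1)$ if $\delta$ is small in terms of $\eta$.
\end{proof}

Let $\widehat H=n\,\E[a_Ta_T^\top\mid x_T]$; here $\nu$ is averaged out. By Proposition~\ref{apriori}(c) and Jensen's inequality, $\E\|\widehat H\|^2\leq Cn$ for large $n$. Let $R$ be the spectral projection of $\widehat H$ onto eigenvalues greater than $4$. Then $\E|Ra_T|^2\geq4\,\E\tr R/n$. Lemma~\ref{isotropy} with $\delta=1$ therefore gives
\begin{equation}\label{top}
\E|Ra_T|^2\leq C\,\En(T).
\end{equation}
Call a center $w$ \emph{regular} if $|a_w(x_T)|\leq2$ and $|Ra_w(x_T)|^2\leq1/T$. By \eqref{choice} and \eqref{top}, $v$ is regular with probability $1-\oo$.

\begin{prop}\label{pairs}
Let $w$ be a conditionally independent copy of $v$ given $x_T$, and let $G=\ip{a_v(x_T)}{a_w(x_T)}$. Along a subsequence, there are numbers $\omega_j\to0$ such that for every fixed $\eta>0$,
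$$
\limsup_{n\to\infty}\ n\,\E\big[G^2\,\one_{\{|G|>\eta,\ v,w\text{ regular}\}}\big]\leq\omega_j .
$$
\end{prop}

\begin{proof}
Fix $L\geq2$. We treat $|G|>L/T$ and $\eta<|G|\leq L/T$ separately.

\medskip

{\bf Large inner products.}
Put $f_v=(I-R)a_v(x_T)$ and $\widetilde G=\ip{f_v}{f_w}$. By the definition of $R$,
\begin{equation}\label{row}
\E[\widetilde G^2\mid x_T,v]\leq4|f_v|^2/n .
\end{equation}
By (G5) and the last claim of Proposition~\ref{apriori}(c), the tensor $\sum_{w}\nabla p_w^T\otimes a_w\otimes a_w$ differs from $\nabla P_TH$ by $o(\sqrt n)$ in $L^2$. Hence
$$
\E\big\|\E[\varphi_T\otimes f_v\otimes f_v\mid x_T]\big\|^2\leq\frac{C\En(T)+o(1)}n .
$$
Let $\beta_v=\E[\varphi_T+a_T\mid x_T,v]$. By the bound on $\alpha_T$ in the proof of Lemma~\ref{energy} and by the choice of $T$, both $\E|\beta_v|^2$ and $\En(T)$ are at most $C/T+o(1)$. By symmetry and \eqref{row},
$$
\E\big\|\E[\beta_v\otimes f_v\otimes f_v\mid x_T]\big\|^2=\E\ip{\beta_v}{\beta_w}\widetilde G^2\leq\E|\beta_v|^2\widetilde G^2\leq\frac{C/T+o(1)}n .
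$$
Subtract the two tensors and apply $I-R$ to the first factor. We obtain
$$
n\,\E\widetilde G^3=n\,\E\big\|\E[f_v^{\otimes3}\mid x_T]\big\|^2\leq C/T+o(1).
$$
Now fix $\eta'>0$ and apply Lemma~\ref{obtuse} at $x_T$. It gives $\widetilde G\geq-\eta'-|Ra_v(x_T)|\,|Ra_w(x_T)|$, unless $(x_T,v)$ or $(x_T,w)$ lies in a set of probability $o(1)$. By \eqref{row}, the exceptions contribute $o(1/n)$ to $\E|\widetilde G|^3$. Using \eqref{row} and \eqref{top} for the rest, and then letting $\eta'\to0$, we get
$$
n\,\E|\widetilde G|^3=n\,\E\widetilde G^3+2n\,\E\widetilde G^2\widetilde G_-\leq C/T+o(1).
$$
For regular $v,w$ we have $|G-\widetilde G|\leq1/T$, so $|G|>L/T$ implies $G^2\leq8(T/L)|\widetilde G|^3$. Thus such pairs contribute at most $C/L+o(1)$.

\medskip

{\bf Small inner products.}
We transport these pairs back to time $0$. By (G1) and Lemma~\ref{entropy}(a), there is a point $x'$ with conditional law $N(x_T,TI)$ given $(v,x_T)$ such that $\E|x'-x_0|^2\leq CT^2$. For the rest of this proof, $\lambda$, $d$ and $S$ are computed with \emph{fresh} weights, independent of $(v,x_0,x_T,x')$. A center chosen with probability $\lambda_w(x')/(tn)$ is then a conditionally independent copy of $v$ given $x_T$. So we must bound
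$$
\E\sum_w\lambda_w(x')\,\Psi_w,\qquad\text{where}\quad\Psi_w=G_w^2\,\one_{\{\eta<|G_w|\leq L/T\}},\quad G_w=\ip{a_v(x_T)}{a_w(x_T)} .
$$
Fix $L'\geq1$ and split the sum into three parts.

The terms with $\lambda_w(x')>L'$ contribute at most
$$
\frac1n\,\E\Big\langle\widehat H,\sum_{w:\,\lambda_w(x')>L'}\lambda_w(x')\,a_w(x_T)a_w(x_T)^\top\Big\rangle\leq\frac C{\sqrt{L'}}+o(1),
$$
by Proposition~\ref{apriori}(c). The terms with $d_w(x_0)>L'$ contribute at most
$$
\frac{L^2}{T^2L'}\,\E\sum_w\lambda_w(x')d_w(x_0)\leq\frac{CL^2}{L'},
$$
by Lemma~\ref{structure}(c). The numbers $\Psi_w$ do not depend on the fresh weights. So by Lemma~\ref{noise} the remaining terms contribute at most
$$
L'\,\E\sum_w\Psi_w\one_{\{d_w(x_0)\leq L'\}}\leq2L'e^{L'/\sigma}\,\E\sum_{w\in S(x_0)}\Psi_w+o(1).
$$
Here we used that the mean number of centers within $4n$ of $x_0$ with weight below $-n/2$ is $o(1)$.

Put $G_w^0=\ip{a_v(x_0)}{a_w(x_0)}$, and define a measure on $[0,16]$ by
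$$
\mu_n(J)=\E\sum_{w\in S(x_0)}(G^0_w)^2\,\one_{\{|G_w^0|\in J\}} .
$$
It does not depend on $j$. Its mass is at most $C$, by Cauchy--Schwarz and Proposition~\ref{apriori}(c). Pass to a subsequence with $\mu_n\to\mu$ weakly. Outside a negligible event, $G_w-G_w^0=o(1)$ uniformly in $w\in S(x_0)$. Hence
$$
\limsup_{n\to\infty}\E\sum_{w\in S(x_0)}\Psi_w\leq4\mu\big([\eta/2,2^{1-j}L]\big)\leq4\mu\big((0,2^{1-j}L]\big).
$$
The last expression is independent of $\eta$ and tends to zero as $j\to\infty$. To finish, let $j\to\infty$, then $L'\to\infty$, then $L\to\infty$.
\end{proof}

For a point $x'$ and a number $M$, define
$$
\mathcal K_M(x')=\Big\{z:\ |z|\leq1,\ \min_{b\in\R}\sum_w\lambda_w(x')\,|\ip{a_w}z-b|\leq M\Big\},\qquad
\chi_M(x')=\max_{z\in\mathcal K_M(x')}\ip{\Pi(x')z}{a_T}.
$$
The base point of $a_w$ is immaterial here, since it can be absorbed in $b$. Note that $0\leq\chi_M\leq|a_T|$.

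\begin{prop}\label{sparse}
Let $0<T'\leq T$. Given $(v,x_T)$, let $x'$ have law $N(x_T,T'I)$, and compute $\chi_M(x')$ with fresh independent weights. There are numbers $\omega_j'\to0$ such that $\limsup_n\E\chi_M(x')\leq\omega_j'$ for every fixed $M$.
\end{prop}

\begin{proof}
Condition on $x_T$, $x'$ and the fresh weights. Index the regular centers by $i$, and write $a_i=a_i(x_T)$ and $\pi_i=n\,\Prob\{v=i\mid x_T\}$. The irregular centers contribute $\oo$, uniformly in $M$. Let $z_i$ attain the maximum in the definition of $\chi_M(x')$ when $v=i$. By Lemma~\ref{structure}(b), with $\Pi,\zeta,\lambda,S$ evaluated at $x'$,
$$
\Pi z_i=\sum_{w\in S}c_{iw}\zeta_w,\qquad\sum_{w\in S}\lambda_w|c_{iw}|\leq M .
$$
We have to bound $n^{-1}\sum_i\pi_i\ip{\Pi z_i}{a_i}$.

Fix $\delta\in(0,1)$. Discard each $w\in S$ with $\lambda_w<\delta$; by Lemma~\ref{structure}(a), the mean number of these is at most $C\delta n$. Among the others, discard those with $\sum_i\pi_i|c_{iw}|>M/\delta^2$; there are at most $\delta n$ of them. Let $N$ be the orthogonal projection onto the span of the discarded vectors $\zeta_w$. Then
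$$
\E|Na_T|^2=n^{-1}\E\ip N{\widehat H}\leq C\sqrt\delta .
$$
So, at a cost of $C\delta^{1/4}$, we may replace $\Pi z_i$ by $(I-N)\Pi z_i$.

Let $Z$ and $A$ be the matrices with rows $\sqrt{\pi_i}(I-N)\Pi z_i$ and $\sqrt{\pi_i}\,a_i$. Then $\|Z\|^2\leq n$ and $\|A\|^2\leq4n$, and it remains to bound $n^{-1}\ip ZA$. We have $Z=\Phi\,\Xi$, where $\Phi_{iw}=\sqrt{\pi_i}\,c_{iw}$, the rows of $\Xi$ are $(I-N)\zeta_w$, and $w$ ranges over the retained indices. Moreover,
$$
\sum_w|\Phi_{iw}|\leq\frac M\delta\sqrt{\pi_i},\qquad\sum_i\sqrt{\pi_i}\,|\Phi_{iw}|\leq\frac M{\delta^2}.
$$
With $\Lambda=M^2/\delta^3$, it follows that
\begin{equation}\label{schur}
\sum_{i'}|(\Phi\Phi^\top)_{ii'}|\sqrt{\pi_{i'}}\leq\Lambda\sqrt{\pi_i}.
\end{equation}
In particular $\Phi\Phi^\top\preceq\Lambda I$, by Schur's test. For an integer $m\geq1$ put $\Gamma=I-(I-\Phi\Phi^\top/\Lambda)^m$. Then $0\preceq\Gamma\preceq I$ and ${\rm rank}\,\Gamma\leq n+1$. The operator norm of $(I-\Gamma)\Phi$ is at most $\sqrt{\Lambda/m}$. Therefore
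$$
\ip ZA=\ip{(I-\Gamma)Z}A+\ip Z{\Gamma A}\leq2\sqrt{n\Lambda/m}\,\|\Xi\|+\sqrt n\,\ip{\Gamma^2}{AA^\top}^{1/2}.
$$
Expanding $\Gamma^2$ and using \eqref{schur} gives $\sum_{i,i'}\sqrt{\pi_i\pi_{i'}}\,|(\Gamma^2)_{ii'}|\leq4^mn$. Separating the small and the large entries of $AA^\top$, we get, for any $\eta>0$,
$$
\ip{\Gamma^2}{AA^\top}\leq\eta\,4^mn+\sqrt{n+1}\,\Big(\sum_{i,i'}\pi_i\pi_{i'}\ip{a_i}{a_{i'}}^2\one_{\{|\ip{a_i}{a_{i'}}|>\eta\}}\Big)^{1/2}.
$$
Since $\E\|\Xi\|^2\leq Cn$, Proposition~\ref{pairs} yields
$$
\limsup_{n\to\infty}n^{-1}\E\ip ZA\leq C\sqrt{\Lambda/m}+\big(\eta\,4^m+\sqrt{\omega_j}\big)^{1/2}.
$$
Let $\eta\to0$, then $m\to\infty$, then $\delta\to0$. The remaining bound does not depend on $M$.
\end{proof}

\subsection{Proof of Theorem~\ref{rigid}}

Fix $\varepsilon\in(0,1/2)$. Take $j$ so large that $T'=T-s\geq T/2$. For a number $M'$ chosen below, consider the set
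$$
\mathcal A=\big\{x':\ |(I-\Pi(x'))a_T|^2\leq1-t+\varepsilon,\ \ \chi_{M'}(x')\leq\varepsilon\big\},
$$
which depends on $(\nu,v,x_T)$. Let $\gamma=N(x_T,T'I)$. We claim that
\begin{equation}\label{bigset}
\Prob\{\gamma(\mathcal A)\geq\varepsilon/4\}=1-\oo,
\end{equation}
even if $M'$ depends on $j$.

Suppose first that $\nu$ is replaced by an independent copy. By Lemma~\ref{structure}(b),
$$
\int|(I-\Pi(x'))a_T|^2\,d\gamma(x')=(1-t)\big(|a_T|^2+\ip{P_{T'}Dy(x_T)\,a_T}{a_T}\big).
$$
Apply Lemma~\ref{isotropy} to the matrix $\E_\nu(P_{T'}Dy(x_T))^2$. Its operator norm is at most $C$, and by (G5) its mean trace is at most $Cn/T$. So the right side above is $1-t+\oo$. When it is at most $1-t+\varepsilon/2$, Markov's inequality shows that the first condition defining $\mathcal A$ holds on a set of $\gamma$-measure at least $\varepsilon/2$. By Proposition~\ref{sparse}, with probability $1-\oo$ the second condition fails on a set of measure at most $\varepsilon/4$. This proves \eqref{bigset} for independent weights. Lemma~\ref{entropy}(b) and (G4) transfer it to the true weights.

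Apply (G1) to the conditional law of $x_s$ given $(\nu,v,x_T)$, and to $\gamma$ conditioned on $\mathcal A$. By Lemma~\ref{entropy}(a),
$$
\E\big[{\rm dist}(x_s,\mathcal A)^2\,\one_{\{\gamma(\mathcal A)\geq\varepsilon/4\}}\big]\leq C_\varepsilon T^2 .
$$
So there is $M_0=M_0(\varepsilon,j)$, not depending on $M'$, such that with probability at least $1-\varepsilon-\oo$ some $x'\in\mathcal A$ lies within $M_0$ of $x_s$.

On this event, take $z_1,\dots,z_4$ and $\Delta$ as in the theorem. We may assume $|\Delta|\geq\delta/2$, since otherwise there is nothing to prove. By \eqref{slack}, for $w\in S(x')$ the number $\ip{a_w}\Delta$ equals $d_w(z_1)-d_w(z_2)+d_w(z_3)-d_w(z_4)$ up to a term independent of $w$. By Lemma~\ref{structure}(c), $\Delta/|\Delta|\in\mathcal K_{M'}(x')$ if we choose $M'=C(M+M_0)^2/\delta$. Consequently
$$
\ip{a_T}\Delta=\ip{(I-\Pi(x'))a_T}\Delta+\ip{\Pi(x')\Delta}{a_T}\leq\big(\sqrt{1-t+\varepsilon}+\varepsilon\big)|\Delta| .
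$$
Since $|\Delta|\leq CM$ and $|a_T-a_s|=o(1)$, this gives the required inequality when $\varepsilon$ is small. The event in the theorem involves neither $j$ nor $\varepsilon$, so we may let $j\to\infty$ and then $\varepsilon\to0$. \qed

\subsection{An application of Theorem~\ref{rigid}}

\begin{corollary}[Monotonicity]\label{mono}
Let $M$ be fixed, let $s$ be bounded, and let $\xi$ be a random unit vector with $|\xi-a_s|=o(1)$. Uniformly in $L\in[0,M]$,
$$
\ip\xi{y(x_s+L\xi)-y(x_s)}\leq o(1).
$$
If $s=0$, the right side can be replaced by $-\min\{L,\lambda_v(x_0)\}+o(1)$.
\end{corollary}

\begin{proof}
Put $x'=x_s+L\xi$, $\Delta=q(x')-q(x_s)$ and $\beta=\ip\xi\Delta$. The left side equals $\beta-L$, and $\beta\geq0$ by \eqref{twopoint}. By Theorem~\ref{rigid} and \eqref{twopoint},
$$
\beta^2\leq(1-t)|\Delta|^2+o(1)\leq L\beta-\lambda_v(x_s)d_v(x')+o(1).
$$
This gives the first claim.

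Let $s=0$. Averaging \eqref{slack} with the weights $\lambda_w(x_0)$ shows that the constant there satisfies $b\geq-|y(x_0)||\Delta|/(tn)=-o(1)$. So $d_v(x')\geq\beta-o(1)$. As $\lambda_v(x_0)$ has bounded mean, $\beta^2\leq(L-\lambda_v(x_0))\beta+o(1)$, and the second claim follows.
\end{proof}

\section{The lower bound on $\theta_n$}\label{final}

Let $\G$ be the $\sigma$-field generated by $(\nu,v,x_T)$. Put $\xi=a_T/|a_T|$ and
$$
Y(x)=\ip\xi{y(x)},\qquad m=\E[Y(x_{2T})\mid\G],\qquad V=\Var(Y(x_{2T})\mid\G),\qquad r=\frac1nP_T|y|^2(x_T).
$$
Given $\G$, the point $x_{2T}$ has law $N(x_T,TI)$. So $Y(x_{2T})$ describes a correction made at a point sampled without regard to $v$, as seen by the constraint $v$.

The conditional covariance matrix of $y(x_{2T})$ depends only on $(\nu,x_T)$. Its trace is at most $nr$, and its operator norm is at most $CT$ by (G2). Since $\E r\leq C$, Lemma~\ref{isotropy} and \eqref{choice} give $\E V\leq C$ and
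\begin{equation}\label{variance}
\E\big[(V-r)\one_{\{r\leq L\}}\big]\leq\oo\qquad\text{for every fixed }L .
\end{equation}
Applied to the matrix $(P_sDy)^2$, the same lemma gives
\begin{equation}\label{slope}
\E|P_sDy(x_s)\,\xi|^2\leq C\,\En(s)+o(1),\qquad1\leq s\leq T .
\end{equation}

\subsection{Auxiliary results}

\begin{lemma}[Exponential moment]\label{expo}
For every $\varepsilon>0$ there is an event $\mathcal O$ of probability $1-\oo$, determined by $\G$ and the path $(x_s)_{T\leq s\leq2T}$, such that
$$
\E\big[e^{-Y(x_{2T})}\one_{\mathcal O}\mid\G\big]\leq\exp(-m+V/2+\varepsilon).
$$
\end{lemma}

\begin{proof}
We write $Y(x_{2T})$, up to a small error, as the endpoint of a martingale, and show that its quadratic variation is almost constant.

Since $Dy$ is bounded, the map $z\mapsto P_TDy(z)\xi$ is $C/\sqrt T$-Lipschitz. So by \eqref{slope}, for $\theta\in[0,1]$ the bounded variable $Y(x_{2T}+\theta\xi)-Y(x_{2T})$ has mean $\oo$. By Corollary~\ref{mono} it is at most $o(1)$. Hence it is $\oo$ in $L^2$, uniformly in $\theta$. Define
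$$
\widetilde Y(z)=\int_0^1Y(z+\theta\xi)\,d\theta,\qquad\Delta(z)=q(z+\xi)-q(z).
$$
We have shown that $\widetilde Y(x_{2T})-Y(x_{2T})$ and $1-\ip\xi{\Delta(x_{2T})}$ are $\oo$ in $L^2$. Since $Dy$ is symmetric, $\nabla\widetilde Y=\Delta-\xi$.

As $s$ decreases from $T$ to $0$, the process $P_s\widetilde Y(x_{2T-s})$ is a martingale given $\G$. Its quadratic variation is
$$
Q=\int_0^T|P_s\Delta(x_{2T-s})-\xi|^2\,ds .
$$
Its endpoints are $m+\oo$ and $Y(x_{2T})+\oo$, and $\E[Q\mid\G]=V+\oo$. The associated exponential martingale has conditional mean one. So it suffices to prove
\begin{equation}\label{qv}
\E\big|Q-\E[Q\mid\G]\big|=\oo .
\end{equation}
Fix $T_0\geq1$ and write $Q=Q'+Q''$, where $Q'$ is the integral over $[0,T_0]$.

We have $\E Q''\leq2\,\E\Var(P_{T_0}Y(x_{2T-T_0})\mid\G)+\oo$. The conditional covariance matrix of $P_{T_0}y(x_{2T-T_0})$ has operator norm at most $CT$. By (G5), its mean trace is at most $n\int_{T_0}^T\En$. Lemma~\ref{isotropy} gives
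$$
\E Q''\leq C\int_{T_0}^T\En(s)\,ds+\oo .
$$
By \eqref{choice}, this is as small as we wish if $T_0$ is large.

It remains to prove \eqref{qv} for $Q'$, with $T_0$ fixed. Fix $\delta\in(0,1)$ and put $M=C_\delta2^{(j+1)/2}+1$, with $C_\delta$ from (G3). Call a point $z$ \emph{bad} if the conclusion of Theorem~\ref{rigid} fails with $z,\xi$ in place of $x_s,a_s$. Put
$$
f(z)=|1-\ip\xi{\Delta(z)}|+\one_{\{z\text{ is bad}\}} .
$$
Then $\E f(x_{2T})=\oo$. We claim that, whenever $|z-z'|\leq M-1$,
\begin{equation}\label{parallel}
|\Delta(z)-\Delta(z')|^2\leq C\big(f(z)+f(z')+\delta\big).
\end{equation}
If $z$ is bad, this holds because $\Delta$ is bounded. Otherwise, $\sqrt{1-t}\,|\Delta(z)+\Delta(z')|\geq2-f(z)-f(z')-\delta$. By \eqref{twopoint}, $(1-t)|\Delta(z)|^2\leq1+f(z)$, and similarly for $z'$. The parallelogram identity now gives \eqref{parallel}.

Call a path \emph{good} if $\int_0^{T_0}P_sf(x_{2T-s})\,ds\leq\delta$. This integral has mean $T_0\,\E f(x_{2T})$, so the path is good with probability $1-\oo$. By \eqref{parallel}, the values of $Q'$ on two good paths within uniform distance $M-1$ differ by at most $CT_0\sqrt\delta$.

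With probability $1-\oo$, the good paths have conditional measure at least $3/4$ given $\G$. Then the good paths on which $Q'$ is at most its conditional median have measure at least $1/4$, and so do those on which it is at least the median. Apply (G3) to both sets. We find that $Q'$ is within $CT_0\sqrt\delta$ of the median with probability at least $1-2\delta-\oo$. Since $Q'\leq CT_0$ and $\delta$ is arbitrary, \eqref{qv} follows.
\end{proof}

\begin{lemma}[The mean]\label{mean}
For every $\varepsilon>0$ there is $\delta>0$ such that every event $\mathcal F$ with $\Prob(\mathcal F)\geq1-\delta$ satisfies $\E[m\one_{\mathcal F}]\geq-\varepsilon-\oo$.
\end{lemma}

\begin{proof}
Smoothing \eqref{kkt} gives $\sum_wp_w^Ta_w=(1-t)P_Ty$. Hence
$$
\E\big[|a_T|\,m\big]=\frac{1-t}{tn}\,\E|P_Ty(x_T)|^2\geq0 .
$$
So it suffices to show that $m_+$ is uniformly integrable as $n\to\infty$ and then $j\to\infty$. We show that $m_+$ is at most a variable bounded in $L^2$ plus a variable which is arbitrarily small in $L^1$.

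Fix $T_0\geq1$. Put $Z=P_{T_0}Y(x_{T_0})$ and $b_s=P_sDy(x_s)\xi$. Condition on $\G$ and run the process backwards from $T$ to $T_0$. By (G7) and It\^o's formula,
\begin{equation}\label{ito}
m=Z+\int_{T_0}^T\alpha_s\ip{b_s}{a_s}\,ds-\int_{T_0}^T\ip{b_s}{\psi_s}\,ds+N,\qquad\E N^2=\int_{T_0}^T\E|b_s|^2\,ds .
\end{equation}
For $\theta\in(0,1)$ we have
$$
\ip{b_s}\xi\leq\theta^{-1}\big(P_sY(x_s+\theta\xi)-P_sY(x_s)\big)+C\theta .
$$
The difference on the right is an average of the bounded increments in Corollary~\ref{mono}, taken at a point distributed as $x_{2s}$ jointly with $(\nu,v)$. So it is at most $o(1)$. As $\theta$ is arbitrary, $\ip{b_s}{a_s}\leq o(1)$. Since $|b_s|\leq C$ and $(\alpha_s)_-\leq(\alpha_s-1)^4$, it follows that $\E(\alpha_s\ip{b_s}{a_s})_+\leq C\En(s)+o(1)$. With \eqref{slope} and \eqref{ito}, this gives
$$
\E(m-Z)_+\leq C\int_{T_0}^T\En+C\Big(\int_{T_0}^T\En\Big)^{1/2}+o(1).
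$$
By \eqref{choice}, this is arbitrarily small for large $T_0$.

It remains to bound $Z_+$. By the Markov property, Lemma~\ref{entropy}(a) at time $T_0$ and (G2), we have $\E(Y(x_0)-Z)^2\leq CT_0^2$. Next, $a_T=a_0+B_T/n$ with $B_T$ independent of $y(x_0)$. Hence $|a_T|\,Y(x_0)-\ip{a_0}{y(x_0)}$ tends to zero in $L^2$. Finally, $v$ is active at $x_0$ and $\ell\leq0$, so
\begin{equation}\label{cover}
\ip{a_0}{y(x_0)}\leq-U_v(x_0)-\frac{|y(x_0)|^2}{2n}.
\end{equation}
By Proposition~\ref{apriori}(b), the positive part of the right side is bounded in $L^2$. So $\E Z_+^2\leq CT_0^2+o(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Let $\gamma_T$ be the density of $N(0,T)$ on the line. Put
$$
b=U_v(x_T)+T/2,\qquad W=\frac{p_v^T(x_T)}{\gamma_T(b)} .
$$
Since $\int\gamma_T(z+T/2)e^z\,dz=1$, the density bound \eqref{count2} gives
\begin{equation}\label{inverse}
\E\,W^{-1}\leq\kappa/t<1 .
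\end{equation}
We will obtain a contradiction by showing that the covering property forces
\begin{equation}\label{goal}
\log W\leq-m+\frac{V-r}2+\oo .
\end{equation}

\medskip

{\bf An upper bound on the multiplier.}
Write $x_0=x_T+g+\tau\xi$ with $g\perp\xi$. Then
$$
\tau=-\ip{B_T}\xi=-T-\ip{B_T}{a_0}+o(1),\qquad z:=b+\tau=U_v(x_0)+o(1).
$$
By Proposition~\ref{apriori}(b), the variables $z$ and $\lambda_v(x_0)$ are tight, uniformly in $j$. In particular, $b/T=1+\oo$.

Let $\tau'$ be an independent $N(0,T)$ variable and put $x^\sharp=x_T+g+\tau'\xi$. Then $x^\sharp=x_0+(\tau'-\tau)\xi$, and $\lambda_v(x_0)\leq\tau'-\tau\leq2T$ with probability $1-\oo$. By Corollary~\ref{mono},
$$
Y(x^\sharp)\leq Y(x_0)-\lambda_v(x_0)+\oo .
$$
Given $(\nu,x_T)$ alone, $x_0$ has law $N(x_T,TI)$. So (G2) gives $|y(x_0)|^2/n=r+o(1)$. Together with \eqref{cover}, this yields
\begin{equation}\label{multiplier}
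\lambda_v(x_0)\leq-z-\frac r2-Y(x^\sharp)+\oo .
\end{equation}

\medskip

{\bf Integrating along the normal.}
Join $x_T$ to $x^\sharp$ by an independent Brownian bridge of duration $T$, and call the resulting path $\omega$. Given $\G$, the pair $(z,\omega)$ has density
\begin{equation}\label{density}
\frac{\lambda_v(x_0)\,\gamma_T(z-b)}{p_v^T(x_T)}\leq\frac{\lambda_v(x_0)\,e^{zb/T}}W
\end{equation}
with respect to the product of Lebesgue measure and Wiener measure started at $x_T$. Here $x_0$ is regarded as a function of $z$ and of the endpoint of $\omega$. Under Wiener measure, $\omega$ has the conditional law of $(x_s)_{T\leq s\leq2T}$.

Fix $\varepsilon,\delta\in(0,1)$, and let $\mathcal O$ be as in Lemma~\ref{expo}. Let $\mathcal B$ be the event that
$$
|z|\leq L,\qquad\lambda_v(x_0)\leq L,\qquad|b/T-1|\leq\varepsilon/L,\qquad W\geq\delta,\qquad\lambda_v(x_0)\leq\varepsilon-z-\frac r2-Y(x^\sharp).
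$$
By \eqref{inverse} and \eqref{multiplier}, $\Prob(\mathcal B)\geq1-2\delta-\oo$ if $L=L(\delta)$ is large. On $\mathcal B$ the density \eqref{density} is at most $Le^{L+1}/\delta$, and $z$ lies in an interval of length $2L$. Hence $\Prob(\mathcal B\cap\{\omega\notin\mathcal O\})=\oo$. So the event $\mathcal B'=\mathcal B\cap\{\omega\in\mathcal O\}$ also has probability at least $1-2\delta-\oo$.

On the other hand, $\int(h-z)_+e^z\,dz=e^h$ for every $h\in\R$. By \eqref{density} and Lemma~\ref{expo},
\begin{align*}
\Prob(\mathcal B'\mid\G)&\leq\frac{e^\varepsilon}W\,\E\Big[\one_{\mathcal O}\int_\R\Big(\varepsilon-z-\frac r2-Y(x_{2T})\Big)_+e^z\,dz\ \Big|\ \G\Big]\\
&\leq\frac1W\exp\Big(3\varepsilon-m+\frac{V-r}2\Big).
\end{align*}
By Markov's inequality, the left side is at least $e^{-\varepsilon}$ with probability at least $1-C\delta/\varepsilon-\oo$. Since $\delta$ is arbitrary, the event
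$$
\mathcal F_0=\big\{\log W\leq4\varepsilon-m+(V-r)/2\big\}
$$
has probability $1-\oo$. This proves \eqref{goal}.

\medskip

{\bf Averaging.}
Let $\mathcal F=\mathcal F_0\cap\{r\leq L'\}$. As $\E r\leq C$, we may fix $L'$ so large that, for large $j$ and then large $n$, we have $\Prob(\mathcal F)\geq1-\varepsilon$ and Lemma~\ref{mean} applies to $\mathcal F$. By \eqref{variance},
$$
\E\big[(V-r)\one_{\mathcal F}\big]\leq\E\big[(V-r)\one_{\{r\leq L'\}}\big]+L'\,\Prob(\mathcal F_0^c)\leq\oo .
$$
Hence $\E[\one_{\mathcal F}\log W]\leq5\varepsilon+\oo$. But Jensen's inequality and \eqref{inverse} give
$$
\E[\one_{\mathcal F}\log W]\geq\Prob(\mathcal F)\log\frac{t\,\Prob(\mathcal F)}\kappa .
$$
Letting $n\to\infty$, then $j\to\infty$, then $\varepsilon\to0$, we obtain $\log(t/\kappa)\leq0$. This contradicts $\kappa<t$ and proves the theorem. \qed

\section{Conclusion}

We have shown that $\theta_n\geq(1-o(1))n$ by analyzing a single convex correction of a random point. The constant $1$ appears to be the natural limit of such an argument. As $t\to1$, the corrected point is pushed towards a vertex of the Voronoi diagram, and for a Poisson process of unit intensity the empty ball at a typical vertex has mean volume $n$ \cite[Section~10.2]{SW}. A larger bound would presumably require locating atypically deep holes. Whether $\theta_n/n$ tends to infinity remains open.

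\end{document}
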